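\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp semiconvexity and optimal regularity]{Sharp semiconvexity estimates and optimal regularity for nonlocal Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions to nonlocal Bellman equations of order $2s$ are semiconvex and belong to $W^{2,1+\eps}$. The kernels may be rough near the origin, and their tails need only be smooth of some order $\theta>2-2s$, a threshold which is sharp. We then show that the conclusions are optimal as well. For every $s\in(0,1)$ and in every dimension, even with $C^\infty$ kernels, neither the exponent in $W^{2,1+\eps}$ nor the Caffarelli--Silvestre exponent in $C^{\max\{1,2s\}+\eps}$ can be chosen independently of the ellipticity constants. In particular, solutions need not be $C^{1,1}$. This improves the main theorem of Ros-Oton, Torres-Latorre, and Weidner and answers two questions from their paper. The semiconvexity estimate also holds for obstacle problems with merely semiconvex obstacles.
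\end{abstract}

\maketitle

\section{Introduction}

This article studies the second derivatives of solutions to Bellman equations and obstacle problems built from the operators
\[
Lu(x)=\text{p.v.}\int_{\R^n}\big(u(x)-u(x+y)\big)K(y)\,dy .
\]
Here $K$ is even and, for some $s\in(0,1)$ and $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:ell}\tag{$K_\asymp$}
(1-s)\lambda|y|^{-n-2s}\le K(y)\le(1-s)\Lambda|y|^{-n-2s}.
\end{equation}
We call this class $\cL_s(\lambda,\Lambda)$. As in \cite{RTW25}, we write $\cL_s(\lambda,\Lambda;k)$ for the subclass in which $|D^jK(y)|\le\Lambda|y|^{-j}K(y)$ for $1\le j\le k$. Second differences are denoted by
\[
\delta_hu(x)=u(x+h)+u(x-h)-2u(x).
\]

\subsection{Fully nonlinear equations}

Let $u$ be a bounded solution to
\begin{equation}\label{eq:bellman}
\inf_{\gamma\in\Gamma}L_\gamma u=0\quad\text{in }B_1,
\end{equation}
with $L_\gamma\in\cL_s(\lambda,\Lambda;2)$. Caffarelli and Silvestre \cite{CaSi09,CaSi11} showed that $u\in C^{\max\{1,2s\}+\eps}(B_{1/2})$ for a small $\eps>0$, and Serra \cite{Ser15} extended the $C^{2s+\eps}$ estimate to rough kernels. Building on work of Cabr\'e, Dipierro, and Valdinoci \cite{CDV22} on the Bernstein technique, Ros-Oton, Torres-Latorre, and Weidner \cite[Theorem 1.1]{RTW25} proved that
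\begin{equation}\label{eq:RTW}
D^2u\ge-C\|u\|_{L^\infty(\R^n)}\quad\text{in }B_{1/2}.
\end{equation}
They left two questions open \cite[Section 1.1]{RTW25}. For smooth kernels, is there any regularity beyond $C^{\max\{1,2s\}+\eps}$? And are solutions $C^{1,1}$, at least for $s\ge1/2$?

Our first result strengthens the conclusion \eqref{eq:RTW} and weakens its hypotheses. Fix $s_0\in(0,s]$, put $r_0=s_0/120$, and fix a smooth radial function $0\le\zeta\le1$ with $\zeta=0$ in $B_{r_0/2}$ and $\zeta=1$ outside $B_{r_0}$. We measure the smoothness of the tail of a kernel by
\begin{equation}\label{eq:tail}\tag{$K_\theta$}
\|\delta_h(\zeta K)\|_{L^1(\R^n)}\le\Lambda_1|h|^\theta\quad\text{for all }h\in\R^n.
\end{equation}
For $k=1,2$, the class $\cL_s(\lambda,\Lambda;k)$ satisfies \eqref{eq:tail} with $\theta=k$. We consider operators
\begin{equation}\label{eq:I}
\cI u=\inf_{\gamma\in\Gamma}\{L_\gamma u-c_\gamma\},\qquad L_\gamma\in\cL_s(\lambda,\Lambda),\qquad \delta_hc_\gamma(x)\ge-C_0|h|^\theta\ \text{ if }x\pm h\in B_1,
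\end{equation}
where $C_0\ge0$ and the functions $c_\gamma$ are equicontinuous in $B_1$.

\begin{theorem}\label{thm:main}
Let $s\in[s_0,1)$ and $\theta\in(2-2s,2]$. Let $\cI$ be as in \eqref{eq:I}, and let $u\in C(B_1)\cap L^\infty(\R^n)$ be a viscosity solution to $\cI u=0$ in $B_1$. Assume one of the following.
\begin{itemize}
\item[(a)] All kernels $K_\gamma$ satisfy \eqref{eq:tail}. In this case put $\|u\|=\|u\|_{L^\infty(\R^n)}$.
\item[(b)] $u\in C^\theta(\R^n)$. In this case put $\|u\|=\|u\|_{C^\theta(\R^n)}$.
\end{itemize}
Then $u\in W^{2,1+\eps}(B_{1/2})$, and
\[
D^2u\ge-C(\|u\|+C_0)\quad\text{in }B_{1/2},\qquad\quad
\|D^2u\|_{L^{1+\eps}(B_{1/2})}\le C(\|u\|+C_0).
\]
Here $\eps>0$ depends only on $n,s_0,\lambda,\Lambda$. The constant $C$ depends in addition on a positive lower bound for $\theta+2s-2$ and, in case (a), on $\Lambda_1$.
\end{theorem}

The $W^{2,1+\eps}$ estimate is new also for smooth kernels, since \eqref{eq:RTW} only says that $D^2u$ is a measure. Both estimates are uniform as $s\nearrow1$.

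\subsubsection*{Optimal regularity}

The next theorem shows that the answer to both questions above is negative, and that the Sobolev exponent in Theorem \ref{thm:main} is optimal.

\begin{theorem}\label{thm:counter}
Let $n\ge1$, $s\in(0,1)$, $p>1$, and $\max\{1,2s\}<\beta<\min\{2,1+2s\}$. There exist $0<\lambda\le\Lambda$, a family $\{L_\gamma\}\subset\cL_s(\lambda,\Lambda;2)$ with
\[
|D^kK_\gamma(y)|\le C_k|y|^{-k}K_\gamma(y)\quad\text{for all }k\ge1\text{ and all }\gamma,
\]
and a bounded classical solution $u\in C^\beta(\R^n)$ to \eqref{eq:bellman}, such that
\[
u\notin W^{2,p}(B_{1/2})\qquad\text{and}\qquad u\notin C^{\beta'}(B_{1/2})\quad\text{for every }\beta'>\beta.
\]
In particular, $u\notin C^{1,1}(B_{1/2})$.
\end{theorem}

The ratio $\Lambda/\lambda$ necessarily blows up as $p\searrow1$ or $\beta\searrow\max\{1,2s\}$. For second order Bellman equations, Fern\'andez-Real \cite{Fer26} recently found solutions in $\R^4$ with exact regularity $C^{2,\sigma}$, for any $\sigma\in(0,1)$. Our construction is different: it is one-dimensional and relies on long jumps. It uses infinitely many kernels, which are not homogeneous. We do not know whether $C^{1,1}$ regularity can fail for homogeneous kernels when $s\ge1/2$.

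The hypothesis $\theta>2-2s$ in Theorem \ref{thm:main}(a) is sharp too.

\begin{theorem}\label{thm:threshold}
Let $n\ge1$. In each of the following cases there are constants $\lambda,\Lambda$, an equation \eqref{eq:bellman}, and a bounded classical solution which is not semiconvex near the origin.
\begin{itemize}
\item[(i)] $s\in(0,1)$, and the family is a single $L\in\cL_s(\lambda,\Lambda)$ satisfying \eqref{eq:tail} with $\theta=2-2s$.
\item[(ii)] $s\in(0,1/2]$, and $\{L_\gamma\}\subset\cL_s(\lambda,\Lambda;1)$.
\end{itemize}
\end{theorem}

Consequently, \eqref{eq:RTW} holds for all the classes $\cL_s(\lambda,\Lambda;1)$ if and only if $s>1/2$.

\subsection{Obstacle problems}

In \cite[Theorem 1.2]{RTW25}, local semiconvexity is proved for the obstacle problem with one operator $L\in\cL_s(\lambda,\Lambda;2)$ and an obstacle $\phi\in C^{2+2s+\eps}(\R^n)$. We allow Bellman operators with rough kernels, and we ask of $\phi$ only what we conclude for $u$.

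\begin{theorem}\label{thm:obstacle}
Let $s$, $\theta$, and $\cI$ be as in Theorem \ref{thm:main}, and let $\phi\in C(B_1)$ satisfy $D^2\phi\ge-C_0$. Let $u\in C(B_1)\cap L^\infty(\R^n)$ be a viscosity solution to
\[
\min\{\cI u,\,u-\phi\}=0\quad\text{in }B_1,
\]
and assume (a) or (b). Then $D^2u\ge-C(\|u\|+C_0)$ in $B_{1/2}$, with $C$ as in Theorem \ref{thm:main}.
\end{theorem}

\subsection{A dyadic argument for second differences}

We do not use the Bernstein technique. As in the Evans--Krylov theory \cite{CaCa95,CaSi11}, we start from the fact that $\delta_hu$ is a supersolution. Its right-hand side is only $O(|h|^\theta)$, so we cannot divide by $|h|^2$ and let $h\to0$. We instead compare consecutive step sizes by means of the identity
\begin{equation}\label{eq:121}
\delta_{2h}u(z)=\delta_hu(z-h)+2\delta_hu(z)+\delta_hu(z+h).
\end{equation}
It shows that a lower bound for $\delta_{2h}u/|2h|^2$ is inherited by $\delta_hu/|h|^2$ at one of any three consecutive points. The following estimate spreads such a bound to all points, with no loss in the leading constant. The extremal operators $M^\pm$ are recalled in Section \ref{sec:prelim}.

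\begin{proposition}[Key estimate]\label{prop:key}
Let $s\in[s_0,1)$, $h\ne0$, $d\ge8|h|$, and let $f\ge0$ be a constant. Let $w\in C(\R^n)\cap L^\infty(\R^n)$ satisfy
\[
M^+w\ge-f\quad\text{and}\quad\min\{w(\cdot-h),\,w,\,w(\cdot+h)\}\le0\qquad\text{in }B_d(x_0).
\]
Then, with $C_*=C_*(n,s_0,\lambda,\Lambda)$,
\[
w(x_0)\le C_*|h|^{2s}\Big(f+d^{-2s}\sup_{\R^n}w_+\Big).
\]
\end{proposition}

The passage from $2h$ to $h$ thus costs $|h|^{2s+\theta-2}$, which is summable over dyadic scales exactly when $\theta>2-2s$. This use of ellipticity at the scale of the increment is close in spirit to the Ishii--Lions method \cite{IsLi90}. A second application of the same iteration shows that $\Delta u+C$ is a Muckenhoupt $A_1$ weight, and this gives the $W^{2,1+\eps}$ estimate.

\subsection{Outline}

Section \ref{sec:prelim} collects the facts about viscosity solutions that we need, and Section \ref{sec:key} proves Proposition \ref{prop:key}. Theorems \ref{thm:main} and \ref{thm:obstacle} are deduced in Section \ref{sec:appl}. Theorems \ref{thm:counter} and \ref{thm:threshold} are proved in Sections \ref{sec:counter} and \ref{sec:threshold}, which do not depend on the earlier sections.

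\section{Preliminaries}\label{sec:prelim}

We write $M^+v=\sup(-Lv)$ and $M^-v=\inf(-Lv)$, where $L$ ranges over $\cL_s(\lambda,\Lambda)$. Inequalities for $D^2u$ are meant in the sense of distributions. Inequalities for nonlocal operators are meant in the viscosity sense of \cite{CaSi09}: a test function for $u$ at $x$ is $C^2$ in a closed ball $V$ centered at $x$, and equals $u$ outside $V$. Thus $\cI u\ge0$ is tested from below and $\cI u\le0$ from above. The obstacle problem means that $u\ge\phi$ and $\cI u\ge0$ in $B_1$, and $\cI u\le0$ in $\{u>\phi\}$.

One may also test with bounded functions that lie on one side of $u$ in $\R^n$ and are only pointwise $C^{1,1}$ at the contact point. Indeed, replacing such a function by a paraboloid in $B_r(x)$ changes each $L_\gamma$ by $O(r^{2-2s})$, uniformly in $\gamma$; compare \cite[Lemma 4.3]{CaSi09}.

The only regularity result we use is the weak Harnack inequality \cite[Theorem 10.4]{CaSi09}, in the following form.

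\begin{lemma}\label{lem:wh}
Let $s\in[s_0,1)$, and let $v\ge0$ be bounded and continuous in $\R^n$, with $M^-v\le f$ in $B_{2r}(x)$ for a constant $f\ge0$. If $|\{v\ge t\}\cap B_r(x)|\ge\mu|B_r|$ for some $\mu>0$, then
\[
t\le C\big(v(x)+r^{2s}f\big),\qquad C=C(n,s_0,\lambda,\Lambda,\mu).
\]
\end{lemma}

\begin{remark}[Truncation]\label{rem:trunc}
Assume (a) or (b), and let $\|u\|+C_0\le1$. Let $\eta\in C_c^\infty(B_1)$, with $0\le\eta\le1$ and $\eta=1$ in $B_{R+1/16}$. Then
\begin{equation}\label{eq:conv}
\big|\delta_h\big((\zeta K_\gamma)*g\big)\big|\le C|h|^\theta\qquad\text{for }g=\eta u\text{ and for }g=(1-\eta)u.
\end{equation}
To see this, let $\delta_h$ fall on $\zeta K_\gamma$ in case (a) and on $g$ in case (b). This is our only use of (a) and (b). In $B_R$ we have
\[
L_\gamma u-c_\gamma=L_\gamma(\eta u)-\tilde c_\gamma,\qquad\tilde c_\gamma=c_\gamma+(\zeta K_\gamma)*((1-\eta)u),
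\]
and likewise for test functions. The $\tilde c_\gamma$ are equicontinuous, by \eqref{eq:ell} and the continuity of translations in $L^1_{\rm loc}$. Hence $\eta u\in C_c(\R^n)$ solves in $B_R$ a problem of the same type as $u$, with $C_0$ replaced by $C$.
\end{remark}

The next lemma follows from Jensen's regularization, as in \cite[Section 5]{CaSi09}.

\begin{lemma}\label{lem:diff}
Let $\cI$ be as in \eqref{eq:I} and $R\le1$. Suppose that $u\in C_c(\R^n)$ satisfies $\cI u\ge0$ in $B_R$ and $\cI u\le0$ in an open set $\Omega\subset B_R$. If a test function $\psi$ touches $\delta_hu$ from below at $x\in\Omega\cap B_{R-|h|}$, then
\[
\sup_\gamma L_\gamma\psi(x)\ge-C_0|h|^\theta.
\]
In particular, $M^-(\delta_hu)\le C_0|h|^\theta$ in $\Omega\cap B_{R-|h|}$.
\end{lemma}

\begin{proof}
We may assume that the contact is strict in $V$. Let
\[
u_\tau=\inf_y\big(u(\cdot+y)+|y|^2/\tau\big),\quad u^\tau=\sup_y\big(u(\cdot+y)-|y|^2/\tau\big),\quad v_\tau=u_\tau(\cdot+h)+u_\tau(\cdot-h)-2u^\tau.
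\]
As $\tau\to0$, we have $v_\tau\to\delta_hu$ uniformly, so $v_\tau-\psi$ attains its minimum over $V$ at points $x_\tau\to x$. The three summands of $v_\tau$ are semiconcave, and their sum is touched from below at $x_\tau$. Hence each of them is pointwise $C^{1,1}$ at $x_\tau$.

After a translation of size $O(\sqrt\tau)$ and the addition of a constant, $u_\tau$ and $u^\tau$ touch $u$ from below and from above, respectively. By the equicontinuity of the $c_\gamma$, there is therefore an index $\gamma=\gamma(\tau)$ with
\[
L_\gamma u^\tau(x_\tau)\le c_\gamma(x_\tau)+o(1),\qquad L_\gamma u_\tau(x_\tau\pm h)\ge c_\gamma(x_\tau\pm h)-o(1).
\]
Thus $L_\gamma v_\tau(x_\tau)\ge-C_0|h|^\theta-o(1)$. Let $\psi_\tau$ equal $\psi+(v_\tau-\psi)(x_\tau)$ in $V$ and $v_\tau$ outside $V$. It touches $v_\tau$ from below at $x_\tau$, so $L_\gamma\psi_\tau(x_\tau)\ge L_\gamma v_\tau(x_\tau)$. Finally, $L_\gamma\psi_\tau(x_\tau)-L_\gamma\psi(x)\to0$ uniformly in $\gamma$, by \eqref{eq:ell} and dominated convergence.
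\end{proof}

\section{The key estimate}\label{sec:key}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume that $x_0=0$ and $w(0)>0$. Let $S=\sup w_+$, and fix a smooth function $0\le b\le1$ with $b(0)=0$ and $b=1$ outside $B_{1/2}$. By \eqref{eq:ell}, $M^+b\le C(n,s_0,\Lambda)$. The supremum
\[
t=\sup_{\R^n}\big(w-Sb(\cdot/d)\big)\ge w(0)>0
\]
is attained at some $\bar x\in B_{d/2}$. The function $v=t+Sb(\cdot/d)-w$ is nonnegative in $\R^n$, vanishes at $\bar x$, and satisfies
\[
M^-v\le f+CSd^{-2s}\quad\text{in }B_{4|h|}(\bar x)\subset B_d.
\]
Let $E=\{v\ge t\}\cap B_{2|h|}(\bar x)$. Since $v\ge t$ wherever $w\le0$, the three sets $E-h$, $E$, and $E+h$ cover $B_{|h|}(\bar x)$. Hence $|E|\ge|B_{|h|}|/3$. Lemma \ref{lem:wh} with $r=2|h|$ now gives $t\le C|h|^{2s}(f+Sd^{-2s})$.
\end{proof}

\section{Application to fully nonlinear equations and obstacle problems}\label{sec:appl}

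Throughout this section we normalize so that $\|u\|+C_0\le1$.

\subsection{Semiconvexity estimates}

\begin{proof}[Proof of Theorem \ref{thm:obstacle} and of the first estimate in Theorem \ref{thm:main}]
We prove that
\begin{equation}\label{eq:semi}
D^2u\ge-C\quad\text{in }B_{3/4}.
\end{equation}
We apply Remark \ref{rem:trunc} with $R=7/8$ and write $u$ for $\eta u$. Let $\Omega=B_{7/8}$ for Theorem \ref{thm:main}, and $\Omega=B_{7/8}\cap\{u>\phi\}$ for Theorem \ref{thm:obstacle}. Put
\[
W_h=\big(-\delta_hu-|h|^2\big)_+\le4,\qquad h_*=r_0^2/16.
\]
Let $0<|h|\le h_*$. At a contact point in $B_{7/8}$ we have $\delta_hu\ge\delta_h\phi\ge-|h|^2$. So in both cases $\{W_h>0\}\cap B_{7/8}\subset\Omega$.

\textbf{Step 1:} Let $R\in[3/4,7/8]$, and let $\xi\in C_c(B_R)$ satisfy $0\le\xi\le1$ and $\xi=1$ in $B_{R-r_0}$. We claim that
\begin{equation}\label{eq:sub}
M^+(\xi W_h)\ge-C|h|^\theta\quad\text{in }B_{R-2r_0}.
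\end{equation}
Let $\varphi$ touch $\xi W_h$ from above at $x\in B_{R-2r_0}$. Shrinking $V$ only decreases $M^+\varphi(x)$, so we may assume $V\subset B_{r_0/2}(x)$. If $W_h(x)=0$, then $\varphi$ has a global minimum at $x$, and $M^+\varphi(x)\ge0$.

Otherwise $x\in\Omega$. The function $\psi$ which equals $-\varphi-|h|^2$ in $V$ and $\delta_hu$ outside $V$ touches $\delta_hu$ from below at $x$. By Lemma \ref{lem:diff}, $L_\gamma\psi(x)\ge-C|h|^\theta$ for some $\gamma$. Moreover,
\begin{align*}
\varphi(x+y)-\varphi(x)&\ge\psi(x)-\psi(x+y)&&\text{for }|y|<r_0,\\
\varphi(x+y)-\varphi(x)&\ge-\varphi(x)\ge\psi(x)&&\text{for all }y.
\end{align*}
We integrate the first inequality against $(1-\zeta)K_\gamma$ and the second against $\zeta K_\gamma$. With \eqref{eq:conv}, this gives
\[
-L_\gamma\varphi(x)\ge L_\gamma\psi(x)+\big((\zeta K_\gamma)*\delta_hu\big)(x)\ge-C|h|^\theta,
\]
which is \eqref{eq:sub}.

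\textbf{Step 2:} Let $N=\lceil4/s_0\rceil$, $a_j=2j/N$, and $R_j=7/8-3jr_0$. Then $R_N\ge3/4$ and $a_{j+1}-a_j\le s_0/2$. We show by induction on $j\le N$ that
\begin{equation}\label{eq:ind}
W_h\le C|h|^{a_j}\quad\text{in }B_{R_j},\quad\text{for all }0<|h|\le h_*.
\end{equation}
The case $j=0$ is trivial. The case $j=N$ gives \eqref{eq:semi} upon letting $h\to0$.

Assume \eqref{eq:ind} for some $j<N$, and take $\xi$ as in Step 1 with $R=R_j$. Write $m(h,\varrho)=\sup_{B_\varrho}W_h$ and $d=|h|^{1/2}\ge8|h|$. Suppose that $\varrho+d\le R_j-2r_0$. By \eqref{eq:121},
\[
\min\{W_h(z-h),W_h(z),W_h(z+h)\}\le\tfrac14W_{2h}(z).
\]
So Proposition \ref{prop:key} applies to $w=\xi W_h-\frac14m(2h,\varrho+d)$ at every point of $B_\varrho$. Since $\sup w_+\le C|h|^{a_j}$, it yields
\[
m(h,\varrho)\le\tfrac14m(2h,\varrho+d)+C\big(|h|^{2s+\theta}+|h|^{s+a_j}\big).
\]
With $a=a_{j+1}\le2$ and $\kappa=\min\{s_0/2,\,2s+\theta-2\}$, it follows that
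\[
\frac{m(h,\varrho)}{|h|^a}\le\frac{m(2h,\varrho+|h|^{1/2})}{|2h|^a}+C|h|^\kappa.
\]
Starting from $\varrho=R_{j+1}$, we use this for $h,2h,\dots,2^kh$, where $2^k|h|\le h_*<2^{k+1}|h|$. The radius grows in total by at most $4h_*^{1/2}=r_0$, so every step is admissible. We obtain $m(h,R_{j+1})\le(4h_*^{-2}+C)|h|^a$, which is \eqref{eq:ind} for $j+1$.
\end{proof}

\subsection{Higher integrability of the Hessian}

\begin{proof}[Proof of the second estimate in Theorem \ref{thm:main}]
In this proof, $c$ denotes positive constants depending only on $n,s_0,\lambda,\Lambda$.

We apply Remark \ref{rem:trunc} with $R=5/8$ and $\eta\in C_c^\infty(B_{3/4})$. By \eqref{eq:semi}, $|\nabla u|\le C$ on the support of $\eta$. Hence $U=\eta u+C|x|^2$ is convex in $\R^n$ for a suitable $C$. The functions $v_h=\delta_hU/|h|^2$ are nonnegative, bounded, and continuous, and Lemma \ref{lem:diff} gives
\begin{equation}\label{eq:super}
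M^-v_h\le C|h|^{\theta-2}\quad\text{in }B_{5/8-|h|}.
\end{equation}
Let $x_0\in B_{9/16}$ and $r\le r_1:=(600\sqrt n)^{-1}$. We claim that the measure $\Delta U$ satisfies
\begin{equation}\label{eq:A1}
\Delta U\ge c\,a-C\quad\text{in }B_r(x_0),\qquad\text{where }a=\frac{\Delta U(B_r(x_0))}{|B_r|}.
\end{equation}
Put $H=3\sqrt n\,r$. Then \eqref{eq:super} holds in $B_{10H}(x_0)$ whenever $|h|\le H$.

\textbf{Step 1:} Let $z\in B_r(x_0)$, and let $\ell$ be a supporting affine function of $U$ at $z$. The convex hull of the points $z\pm He_i$ contains $B_{3r}(z)\supset B_{2r}(x_0)$. Therefore
\[
0\le U-\ell\le\max_i\delta_{He_i}U(z)\quad\text{in }B_{2r}(x_0).
\]
Testing $\Delta(U-\ell)$ with a cutoff function gives $\max_iv_{He_i}(z)\ge ca$. So there is a coordinate vector $e$ such that $v_{He}\ge ca$ on a subset of $B_r(x_0)$ of measure at least $|B_r|/n$.

\textbf{Step 2:} Write $h_k=2^{-k}He$ and $v_k=v_{h_k}$. Fix $k_0\ge6$ with $\sum_{k>k_0}C_*2^{-ks_0}\le1/2$. By \eqref{eq:121}, $v_0$ is a convex combination of fewer than $2^{k_0+1}$ translates of $v_{k_0}$, by vectors shorter than $H$. By Step 1, $v_{k_0}\ge ca$ on a subset of $B_{2H}(x_0)$ of measure at least $2^{-k_0-1}|B_r|/n$. We apply Lemma \ref{lem:wh} with radius $4H$ at each point of $B_{2H}(x_0)$. Since $H^{2s}|h_{k_0}|^{\theta-2}\le C$, we find
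\[
v_{k_0}\ge ca-C\quad\text{in }B_{2H}(x_0).
\]

\textbf{Step 3:} Let $d_k=2^{-k/2}H$, $\varrho_{k_0}=2H$, and $\varrho_k=\varrho_{k-1}-d_k$ for $k>k_0$. Then $\varrho_k\ge H$ and $d_k\ge8|h_k|$. Let $m_k=\inf_{B_{\varrho_k}(x_0)}v_k\ge0$. By \eqref{eq:121} and \eqref{eq:super}, Proposition \ref{prop:key} applies to $w=m_{k-1}-v_k$, with $h=h_k$ and $d=d_k$, at every point of $B_{\varrho_k}(x_0)$. As $w\le m_{k-1}$ in $\R^n$, we get
\[
m_k\ge(1-C_*2^{-ks})\,m_{k-1}-C2^{-k(2s+\theta-2)}.
\]
By the choice of $k_0$, it follows that $m_k\ge\frac12m_{k_0}-C$ for all $k>k_0$. Letting $k\to\infty$ gives $\partial_{ee}U\ge ca-C$ in $B_H(x_0)$. Since $\Delta U\ge\partial_{ee}U$, this proves \eqref{eq:A1}.

\textbf{Step 4:} Let $U_\tau$ be a mollification of $U$ at scale $\tau<1/32$, and let $f=\Delta U_\tau+C$, with $C$ from \eqref{eq:A1}. We average \eqref{eq:A1} over translations and apply it in circumscribed balls. This gives
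\[
\fint_Qf\le A\inf_Qf
\]
for all cubes $Q\subset B_{17/32}$ of diameter at most $r_1$, with $A=A(n,s_0,\lambda,\Lambda)\ge1$.

We conclude by the classical reverse H\"older argument \cite{CoFe74}. Fix such a cube $Q$, and let $t>t_0:=\fint_Qf$. On the Calder\'on--Zygmund cubes of $f$ at height $t$ we have $f>t/A$, so
\[
\int_{Q\cap\{f>t\}}f\le2^nt\,|Q\cap\{f>t/A\}|.
\]
Multiplying by $\eps t^{\eps-1}$, with $\eps\le1$, and integrating over $t>t_0$, we obtain
\[
\fint_Qf^{1+\eps}\le t_0^{1+\eps}+2^n\eps A^2\fint_Qf^{1+\eps}.
\]
Take $\eps=2^{-n-1}A^{-2}$, and cover $B_{1/2}$ by cubes of a fixed size. On these $t_0\le C$, because $U$ is convex and $|U|\le C$ in $B_1$. Thus $\|f\|_{L^{1+\eps}(B_{1/2})}\le C$. Since $0\le D^2U_\tau\le f$, the result follows as $\tau\to0$.
\end{proof}

\section{Optimality of the H\"older and Sobolev exponents}\label{sec:counter}

All our examples depend on one variable. For $k:(0,\infty)\to\R$ and $u:\R\to\R$ we write
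\[
A_ku(z)=\int_0^\infty\delta_yu(z)\,k(y)\,dy.
\]

\begin{remark}[Passage to $\R^n$]\label{rem:lift}
Our kernels have the form
\[
k(y)=\lambda_0y^{-1-2s}+\sum_jr_j^{-1-2s}\vartheta_j(y/r_j).
\]
Here $\lambda_0>0$, $r_{j+1}\le r_j/2$, and the $\vartheta_j\ge0$ are uniformly bounded and supported in a fixed compact subset of $(0,\infty)$. For $n\ge2$, take an even probability density $\psi\in C_c^\infty(\R^{n-1})$ and set
\[
K(y_1,y')=c_{n,s}\lambda_0|y|^{-n-2s}+\sum_jr_j^{-n-2s}\vartheta_j(|y_1|/r_j)\,\psi(y'/r_j),
\]
with $c_{n,s}$ chosen so that $\int K(y_1,y')\,dy'=k(|y_1|)$. Then $L=-A_k$ on functions of $x_1$. The $j$-th term is supported where $|y|\asymp r_j$, so $K$ satisfies \eqref{eq:ell}. If the $\vartheta_j$ are bounded in $C^l$, then also $|D^lK(y)|\le C|y|^{-l}K(y)$. It is therefore enough to work with $n=1$.
\end{remark}

To prove Theorem \ref{thm:counter} we choose the solution first and the equation afterwards. We construct a convex function $u$ which is singular on a Cantor set. Then, for each point $x$, we find a kernel $k$ such that $A_ku$ is maximal at $x$. The kernel is assembled scale by scale. At each scale $u''$ has a small bump on one side, and we move the maximum to $x$ by adjusting how much of this bump the kernel sees.

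\subsection{A single scale}

Fix
\[
\mu=\tfrac1{400},\qquad I=[-30,30],\qquad J=[\mu,3\mu],\qquad J'=[\tfrac74\mu,\tfrac94\mu].
\]
Let $\chi=\chi_0+\chi_1$, where $\chi_0,\chi_1$ are smooth with values in $[0,1]$, and:
\begin{itemize}
\item $\chi_0$ is even, nonincreasing in $|t|$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$;
\item $\chi_1$ is supported in $[7,9]$, and $\int\chi_1=8\mu$.
\end{itemize}
Let $k_0$ and $k_1$ be smooth probability densities supported in $[4,5]$ and $[11,12]$, respectively. For $\tau\in[0,1]$ put
\[
k_\tau=(1-\tau)k_0+\tau k_1,\qquad G_\tau(t)=\int_0^\infty(y-|t|)_+k_\tau(y)\,dy.
\]
Then $A_{k_\tau}u=G_\tau*u''$ for $u\in W^{2,1}_{\rm loc}(\R)$. The function $G_\tau$ is even, nonincreasing in $|t|$, and supported in $[-12,12]$. Moreover,
\begin{equation}\label{eq:G}
0\le G_\tau\le12,\qquad G_\tau'=-1\ \text{ on }(0,4),\qquad G_\tau'=-\tau\ \text{ on }(5,11).
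\end{equation}

\begin{lemma}\label{lem:one}
Let $\nu\ge0$ be an integrable function supported in $J$, with $\int\nu\le\mu$, and let $F_\tau=G_\tau*(\chi+\nu)$. For every $x\in J$ and $|q|\le\mu$ there is $\tau\in[0,1]$ such that
\begin{align*}
F_\tau(z)-F_\tau(x)&\le q(z-x)-(z-x)^2&&\text{for }|z|\le1,\\
F_\tau(z)-F_\tau(x)&\le q^2/4&&\text{for all }z\in\R.
\end{align*}
\end{lemma}

\begin{proof}
For $|z|\le1$, \eqref{eq:G} gives $(G_\tau*\chi_0)'(z)=-2z$ and $(G_\tau*\chi_1)'(z)=8\mu\tau$. Thus
\[
F_\tau'(z)=-2z+8\mu\tau-\int\operatorname{sgn}(z-t)\,\nu(t)\,dt.
\]
In particular $F_\tau+z^2$ is concave on $[-1,1]$. Also $F_0'(x)\le-\mu$ and $F_1'(x)\ge\mu$, so we can choose $\tau$ with $F_\tau'(x)=q$. This proves both inequalities for $|z|\le1$.

The function $G_\tau*\chi_0$ is even and nonincreasing in $|z|$, since both factors are. So for $|z|\ge1$,
\[
G_\tau*\chi_0(z)\le G_\tau*\chi_0(1)=G_\tau*\chi_0(x)-(1-x^2).
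\]
As $0\le G_\tau*(\chi_1+\nu)\le108\mu<1-x^2$, we conclude that $F_\tau(z)\le F_\tau(x)$.
\end{proof}

\subsection{The singular function}

Let $\beta$ and $p$ be as in Theorem \ref{thm:counter}, and put
\[
a=2-\beta\in(0,1),\qquad\alpha=\beta-2s\in(0,1).
\]
For $\rho>0$ let $N=\lfloor\frac\mu{10}\rho^{a-1}\rfloor$. As $\rho\to0$, we have $N\rho^{1-a}\to\mu/10$ and $N\rho\to0$. We fix $\rho$ so small that
\begin{equation}\label{eq:N}
N\rho^{1-ap}\ge1,
\end{equation}
and that there are maps $S_i(t)=t_i+\rho t$, $1\le i\le N$, for which the intervals $S_i(I)$ are disjoint subsets of $J'$. From now on, constants may depend on $\rho$.

For a word $\omega=(i_1,\dots,i_j)$ of length $|\omega|=j\ge0$, let $S_\omega=S_{i_1}\circ\dots\circ S_{i_j}$. Define
\[
g_j=\sum_{|\omega|=j}\chi\circ S_\omega^{-1},\qquad g=\sum_{j\ge0}\rho^{-aj}g_j,\qquad J_j=\bigcup_{|\omega|=j}S_\omega(J),\qquad E=\bigcap_{j\ge0}J_j,
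\]
and let $d(x)=\dist(x,E)$. Since $\int\chi\le5$ and $N\rho^{1-a}\le\mu/10$, the function $\nu=g-\chi$ satisfies the assumptions of Lemma \ref{lem:one}. We fix a convex function $U$ with $U''=g$.

For each $j$ we have the decomposition
\begin{equation}\label{eq:self}
g=b_j+\rho^{-aj}\sum_{|\omega|=j}g\circ S_\omega^{-1},\qquad b_j=\sum_{i<j}\rho^{-ai}g_i\le C\rho^{-aj}.
\end{equation}
Now $0\le g_i\le1$, and $g_i=1$ on $S_\omega(I)$ whenever $|\omega|>i$. Hence
\begin{equation}\label{eq:bmax}
b_j=\max_\R b_j\quad\text{on }S_\omega(I),\quad\text{for }|\omega|=j.
\end{equation}

An interval of length $r\in(\rho^{j+1},\rho^j]$ meets at most two of the intervals $S_\omega(I)$ with $|\omega|=j$. By \eqref{eq:self}, the integral of $g$ over it is at most $Cr^{1-a}$. Moreover, $g_j$ is supported in $\{d\le60\rho^j\}$. So $g$ is smooth outside $E$, and
\begin{equation}\label{eq:gbounds}
\int_{x-r}^{x+r}g\le Cr^{\beta-1}\quad(x\in\R,\ r>0),\qquad\quad|g^{(l)}|\le Cd^{\beta-2-l}\quad(l=0,1,2).
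\end{equation}
In particular $U\in C^\beta_{\rm loc}(\R)$.

In the other direction, $g\ge\rho^{-aj}$ on $S_\omega([-1,1])$ for $|\omega|=j$. So $U'$ increases by at least $2\rho^{j(\beta-1)}$ across this interval, which has length $2\rho^j$. Also, by \eqref{eq:N},
\[
\int_{J'}g^p\ge\sum_{j\ge1}\rho^{-apj}\int g_j^p\ge2\sum_{j\ge1}(N\rho^{1-ap})^j=\infty.
\]
Therefore
\begin{equation}\label{eq:bad}
U\notin W^{2,p}(J'),\qquad U\notin C^{\beta'}(J')\quad\text{for every }\beta'>\beta.
\end{equation}

The singular part $y^{-1-2s}$ of the kernels will be treated as a perturbation. For $P\in C(J)\cap C^2(J\setminus E)$ we use the norm
\[
\|P\|_*=\|P\|_{C^\alpha(J)}+\sup_{J\setminus E}\big(d^{1-\alpha}|P'|+d^{2-\alpha}|P''|\big).
\]
By \eqref{eq:gbounds}, $\|U\|_*<\infty$.

\begin{lemma}\label{lem:pert}
Let $u$ be compactly supported, smooth outside $E$, and equal to $U$ on $[-20,20]$. Then $P=A_{y^{-1-2s}}u$ satisfies $\|P\|_*<\infty$.
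\end{lemma}

\begin{proof}
Since $u\in C^\beta(\R)$, the function $P$ is bounded, and
\[
|\delta_yu(x)-\delta_yu(z)|\le C\min\{y^\beta,\,|x-z|\,y^{\beta-1}\}.
\]
Integrating against $y^{-1-2s}$ gives $|P(x)-P(z)|\le C|x-z|^\alpha$.

Let $x\in J\setminus E$, $d=d(x)$, and $l\in\{1,2\}$. We split the integral defining $P$ at the fixed value $y=d/2$ and differentiate $l$ times at $x$. For $y\le d/2$, \eqref{eq:gbounds} gives $|\delta_yu^{(l)}(x)|\le Cy^2d^{\beta-2-l}$, so this part contributes at most $Cd^{\alpha-l}$. For $r\ge d/2$, \eqref{eq:gbounds} gives $\int_r^{2r}|\delta_yu^{(l)}(x)|\,dy\le Cr^{\beta+1-l}$. So the range $r\le y\le2r$ contributes at most $Cr^{\alpha-l}$. Since $\alpha<1$, summing over dyadic $r$ yields $|P^{(l)}(x)|\le Cd^{\alpha-l}$.
\end{proof}

\subsection{Construction of the equation}

\begin{proposition}\label{prop:max}
There are $\kappa,C_1>0$ with the following property. If $\|P\|_*\le\kappa$ and $x\in J$, then there are $m\in\{0,1,\dots,\infty\}$ and $\tau_j\in[0,1]$ such that, for
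\[
\bar k_x(y)=\sum_{j=0}^m\rho^{-j(1+2s)}k_{\tau_j}(y/\rho^j),\qquad\Phi=A_{\bar k_x}U+P,
\]
we have $\Phi(x)=\max_J\Phi$ and $|\Phi(x)|\le C_1$.
\end{proposition}

\begin{proof}
Let $c=\mu\rho/4$ and $\kappa=c^3/2$. Let $m=\sup\{j:x\in J_j\}$.

\textbf{Step 1:} We choose the $\tau_j$. Suppose first that $m<\infty$. Then $x\notin J_{m+1}$, while $E\subset\bigcup_{|\omega|=m+1}S_\omega(J')$. So $d(x)\ge2c\rho^m$. We put
\[
q=-\rho^{m(1-\alpha)}P'(x),\qquad\text{so that}\quad|q|\le\kappa/c=c^2/2\le\mu,
\]
and we set $q_m=q$ and $q_j=0$ for $j<m$. If $m=\infty$, we set $q=0$ and $q_j=0$ for all $j$.

For each integer $j\le m$, write $x=S_\omega(x_j)$ with $|\omega|=j$ and $x_j\in J$. Let $\tau_j$ be given by Lemma \ref{lem:one} for the point $x_j$ and the slope $q_j$. Let $\Phi_j$ be the contribution of the $j$-th term of $\bar k_x$ to $A_{\bar k_x}U$. By scaling and \eqref{eq:self},
\[
\Phi_j=\rho^{j(1-2s)}G_{\tau_j}(\cdot/\rho^j)*b_j+\rho^{j\alpha}\sum_{|\omega'|=j}F_{\tau_j}\circ S_{\omega'}^{-1}.
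\]
The first term attains its global maximum at $x$, by \eqref{eq:bmax} and because $[x-12\rho^j,x+12\rho^j]\subset S_\omega(I)$. The terms of the sum are nonnegative translates of one another. Their supports are disjoint, since $F_{\tau_j}$ is supported in $[-14,21]\subset I$. Thus, with $t=(z-x)/\rho^j$, Lemma \ref{lem:one} gives
\begin{align}
\Phi_j(z)-\Phi_j(x)&\le\rho^{j\alpha}(q_jt-t^2)&&\text{if }|t|\le1/2,\label{eq:near}\\
\Phi_j(z)-\Phi_j(x)&\le\rho^{j\alpha}q_j^2/4&&\text{for all }z.\label{eq:far}
\end{align}
Moreover $0\le\Phi_j\le C\rho^{j\alpha}$, which proves that $|\Phi(x)|\le C_1$.

\textbf{Step 2:} Let $z\in J$ and $r=|z-x|>0$. We show that $\Phi(z)\le\Phi(x)$.

\emph{Case 1: $m<\infty$ and $r\le c\rho^m$.} Then $d\ge c\rho^m$ between $x$ and $z$, so
\[
P(z)-P(x)\le P'(x)(z-x)+\kappa c^{-2}\rho^{m(\alpha-2)}r^2.
\]
We use \eqref{eq:near} for $j=m$ and \eqref{eq:far} for $j<m$. The linear terms cancel by the choice of $q$, and
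\[
\Phi(z)-\Phi(x)\le(\kappa c^{-2}-1)\rho^{m(\alpha-2)}r^2\le0.
\]

\emph{Case 2: $m=\infty$ or $r>c\rho^m$.} Let $j$ be the largest integer with $0\le j\le m$ and $r\le\rho^j/2$. It exists because $0<r\le2\mu$, and it satisfies $r\ge c\rho^j$. We use \eqref{eq:near} for this index and \eqref{eq:far} for all the others. Since $P(z)-P(x)\le\kappa\rho^{j\alpha}$, we get
\[
\Phi(z)-\Phi(x)\le\rho^{j\alpha}\big(-c^2+|q|+\kappa\big)\le0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
It remains to make the kernels uniformly elliptic and the maximal values equal to zero. We make the following choices, in this order.

Take $\lambda_1>0$ with $2\lambda_1\|U\|_*\le\kappa/2$, and put $B=C_1/(2\lambda_1)$. Take $u$ as in Lemma \ref{lem:pert}, with
\[
u(t)=B\quad\text{for }30\le|t|\le33,\qquad u(t)=-B\quad\text{for }34\le|t|\le37.
\]
Take $\lambda_0>0$ with $\lambda_0\|A_{y^{-1-2s}}u\|_*\le\kappa/2$. Then
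\[
P=\lambda_0A_{y^{-1-2s}}u-2\lambda_1U
\]
satisfies $\|P\|_*\le\kappa$. Finally, let $k^+$ and $k^-$ be smooth probability densities supported in $[31,32]$ and $[35,36]$, respectively. On $J$ we have $A_{k^\pm}u=\pm2B-2U$.

For $x\in J$, let $\bar k_x$ and $\Phi$ be as in Proposition \ref{prop:max}. Put $\sigma=\Phi(x)/C_1\in[-1,1]$ and
\[
K_x(y)=\lambda_0y^{-1-2s}+\bar k_x(y)+\lambda_1\Big(\frac{1-\sigma}2k^+(y)+\frac{1+\sigma}2k^-(y)\Big).
\]
Since $\bar k_x$ vanishes for $y>12$, we have $A_{\bar k_x}u=A_{\bar k_x}U$ on $J$. Therefore
\[
A_{K_x}u(z)=\Phi(z)-2\lambda_1B\sigma=\Phi(z)-\Phi(x)\le0\quad\text{for }z\in J,
\]
with equality at $z=x$. In other words,
\[
\inf_{x\in J}\big(-A_{K_x}u\big)=0\quad\text{everywhere in }J.
\]
As $u\in C^\beta(\R)$ with $\beta>2s$, this holds classically, and hence also in the viscosity sense.

The kernels $K_x$ have the form described in Remark \ref{rem:lift}, with profiles bounded in every $C^l$ uniformly in $x$. The change of variables $t=2\mu+\mu x_1$ preserves this form, and it turns $J$ into $[-1,1]$ and $J'$ into $[-\frac14,\frac14]$. The theorem now follows from Remark \ref{rem:lift} and \eqref{eq:bad}.
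\end{proof}

\section{Optimality of the assumptions on the kernels}\label{sec:threshold}

The examples in this section use a resonance between oscillating kernels and oscillating exterior data. This idea comes from \cite[Section 5]{Ser15}; see also \cite[Proposition 6.1]{RoSe16}.

We need Banach's theorem on lacunary coefficients \cite[Chapter XII, Section 7]{Zyg59}. It states that if $n_j$ are positive integers with $n_{j+1}\ge2n_j$, and $(a_j)\in\ell^2$ is real, then there is a continuous, even, $2\pi$-periodic function $G$ with $\int_{-\pi}^\pi G(t)\cos(n_jt)\,dt=a_j$ for all $j$. By adding a constant we can also prescribe the mean of $G$.

For a kernel $k\asymp y^{-1-2s}$ we have $A_k\cos(\xi\,\cdot)=-m(\xi)\cos(\xi\,\cdot)$, with the symbol
\[
m(\xi)=2\int_0^\infty(1-\cos\xi y)\,k(y)\,dy\asymp|\xi|^{2s}.
\]

\begin{proof}[Proof of Theorem \ref{thm:threshold}(i), and of (ii) for $s<1/2$]
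Let $\theta=2-2s$ and $W(y)=\sum_{j\ge1}4^{-j\theta}\cos(4^jy)$. Take $\eta\in C_c^\infty((\pi,7\pi))$ with $0\le\eta\le1$ and $\eta=1$ on $[2\pi,6\pi]$, and set
\[
k(y)=y^{-1-2s}+\eta(y)\big(1+\|W\|_{L^\infty}+W(y)-y^{-1-2s}\big).
\]
Since $\sum_j4^{-j\theta}\min\{1,16^j|h|^2\}\le C|h|^\theta$, the kernel given by Remark \ref{rem:lift} satisfies \eqref{eq:tail}. If $s<1/2$, then $W\in C^1$, so the operator also belongs to some class $\cL_s(\lambda,\Lambda;1)$.

Take $G$ with mean zero and $\int_{-\pi}^\pi G(t)\cos(4^jt)\,dt=1/j$. Let $g=G\mathbf 1_{[3\pi,5\pi]}$. For $|x|<1$,
\[
A_kg(x)=\int_{3\pi}^{5\pi}G(t)\,W(t-x)\,dt=\sum_{j\ge1}\frac{4^{-j\theta}}j\cos(4^jx).
\]
Hence the function
\[
u(x)=g(x)+\sum_{j\ge1}a_j\cos(4^jx),\qquad a_j=\frac{4^{-j\theta}}{j\,m(4^j)}\asymp\frac{16^{-j}}j,
\]
solves $A_ku=0$ in $(-1,1)$. The series converges in $C^\beta$ for every $\beta<2$, so $u$ is a classical solution. But Fatou's lemma gives
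\[
\liminf_{h\to0}\frac{-\delta_hu(0)}{h^2}\ge\sum_{j\ge1}16^ja_j=\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(ii) for $s=1/2$]
\textbf{Step 1:} We choose a kernel whose symbol is not monotone. Let $T>0$, let $R\ge8$ be an integer, and put $\xi_j=R^{j^2}$ for $j\ge1$. Let $\vartheta$ be a smooth probability density supported in $\{|y-\pi|\le1/10\}$. Take $\eta\in C_c^\infty((1/2,12\pi))$ with $0\le\eta\le1$ and $\eta=1$ on $[1,11\pi]$. Set
\[
k(y)=y^{-2}+\eta(y)(4-y^{-2})+T\sum_{j\ge1}\xi_j^2\,\vartheta(\xi_jy).
\]
The $j$-th term of the sum contributes at least $3T\xi_j$ to $m(\xi_j)$, and at most $T\xi_j/2$ to $m(2\xi_j)$. The rest of $k$ contributes at most $C(1+T/R)\xi_j$ to $m(2\xi_j)$. So, for large $T$ and $R$,
\begin{equation}\label{eq:symbol}
m(\xi_j)\ge3T\xi_j,\qquad m(2\xi_j)\le T\xi_j.
\end{equation}

\textbf{Step 2:} We construct the equation and its solution. Let
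\[
c_j(x)=\frac{(1-\cos\xi_jx)^2}{j\xi_j}=\frac{\frac32-2\cos\xi_jx+\frac12\cos2\xi_jx}{j\xi_j},\qquad f=\sup_jc_j.
\]
The function $f$ is Lipschitz and $2\pi$-periodic. Let $\bar f$ be its mean. By Fourier series, there is a periodic solution $u_0\in H^2_{\rm loc}\subset C^{3/2}$ to $A_ku_0=\bar f-f$.

Take $G$ with $\int_{-\pi}^\pi G=1$ and
\[
\int_{-\pi}^\pi G(t)\cos(\xi_jt)\,dt=\int_{-\pi}^\pi G(t)\cos(2\xi_jt)\,dt=\frac1j.
\]
Let $u=G\mathbf 1_{[3\pi,5\pi]}$ for $2\le|t|\le9\pi$, let $u$ be constant for $9\pi<|t|\le10\pi$, and let $u=u_0$ elsewhere. Since $k=4$ on $[1,11\pi]$, we have $A_k(u-u_0)=4\int(u-u_0)$ in $(-1,1)$. So we can choose the constant in such a way that $A_ku=-f$ in $(-1,1)$.

Next take smooth functions $\ell_j$, supported in $(\pi,8\pi)$, with $\int\ell_j=0$, $\xi_j|\ell_j|+|\ell_j'|\le C$, and
\[
\ell_j(y)=\frac1{\xi_j}\Big(\frac3{2j}-2\cos\xi_jy+\frac12\cos2\xi_jy\Big)\quad\text{on }[2\pi,6\pi].
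\]
For $|x|<1$ we have $A_{\ell_j}u(x)=\int_{3\pi}^{5\pi}G(t)\,\ell_j(t-x)\,dt=c_j(x)$. Therefore
\[
\inf_j\big(-A_{k+\ell_j}u\big)=f-\sup_jc_j=0\quad\text{in }(-1,1).
\]
For large $R$, Remark \ref{rem:lift} turns the kernels $k+\ell_j$ into a family in one class $\cL_{1/2}(\lambda,\Lambda;1)$.

\textbf{Step 3:} We show that $u_0$ is not semiconvex near $0$. For a continuous periodic function $\varphi$ and $\tau>0$, let
\[
Q_\tau\varphi=\sum_{\xi\in\mathbb Z\setminus\{0\}}\frac{\xi^2e^{-\tau\xi^2}}{m(\xi)}\,\hat\varphi(\xi)=\int_{-\pi}^\pi\varphi\,H_\tau .
\]
Then $-Q_\tau f$ is the integral of $u_0''$ against the heat kernel centered at $0$. So it suffices to show that $Q_\tau f\to+\infty$ as $\tau\to0$.

Differentiating the formula for $m$ term by term gives $|m^{(l)}(\xi)|\le C_l|\xi|^{1-l}$. The multiplier of $Q_\tau$ then satisfies the same bounds, uniformly in $\tau$. By summation by parts, its smooth dyadic piece at frequency $2^i$ has a kernel bounded by $C4^i(1+2^i|x|)^{-3}$ on $[-\pi,\pi]$. Hence $|H_\tau(x)|\le Cx^{-2}$ there. Now
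\[
0\le\sum_jc_j-f\le\sum_{i<j}\min\{c_i,c_j\}\le C\sum_{i<j}\min\{\xi_ix^2,\xi_j^{-1}\},
\]
and so
\[
\Big|Q_\tau f-\sum_jQ_\tau c_j\Big|\le C\sum_{i<j}(\xi_i/\xi_j)^{1/2}\le C.
\]
Finally, with $t_j=\tau\xi_j^2$, \eqref{eq:symbol} gives
\[
Q_\tau c_j=\frac{2\xi_j}j\Big(\frac{e^{-4t_j}}{m(2\xi_j)}-\frac{e^{-t_j}}{m(\xi_j)}\Big)\ge\frac2{Tj}\Big(e^{-4t_j}-\frac13e^{-t_j}\Big).
\]
Each term with $t_j\le1/3$ is at least $c/j$. The sum of the remaining terms is bounded below, because the $t_j$ grow at least geometrically. Thus $Q_\tau f\to+\infty$.
\end{proof}

\end{document}
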